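\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cH{{\mathcal H}}
\def\cI{{\mathcal I}}
\def\cJ{{\mathcal J}}
\def\cM{{\mathcal M}}
\def\cP{{\mathcal P}}
\def\cR{{\mathcal R}}
\def\cV{{\mathcal V}}
\def\fa{{\mathfrak a}}
\def\vol{\operatorname{vol}}

\title[Triple Correlation and Level Repulsion]{On Triple Correlation and Level Repulsion for Rectangular Billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A rectangular billiard has eigenvalues $\alpha m^2+n^2$. We prove that their triple correlation, averaged over $\alpha$ in any compact interval, is Poissonian with a power saving. Aistleitner, Blomer and Radziwi\l\l{} proved this on average over the two-parameter family of all flat tori, in which the rectangles form a null set. We deduce level repulsion for the strongly coupled \v{S}eba billiard with its scatterer at the centre or at any other rational point: on average over $\alpha$, the proportion of spacings below $s$ is $O(s^2)$. This is the predicted order.
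\end{abstract}

\maketitle

\section{Introduction}

The Berry--Tabor conjecture \cite{BT} predicts that the energy levels of a generic integrable system have the local statistics of a Poisson process. It is open even for the rectangle. \v{S}eba \cite{Seba} added a point scatterer to the rectangle and observed numerically that the new levels repel one another. Shigehara \cite{Shig} pointed out that the effect survives at high energy only if the coupling is renormalised, which is now called strong coupling. Assuming Poisson statistics for the unperturbed levels, Bogomolny, Gerland and Schmit \cite{BGS} found that the spacing density vanishes linearly at zero when all modes couple equally to the scatterer. The proportion of spacings below $s$ should therefore have order $s^2$, in contrast to order $s$ for a Poisson sequence.

Rigorous results for the unperturbed problem mostly concern pairs of levels. Sarnak \cite{Sarnak} proved Poissonian pair correlation for almost all flat two-tori, and Eskin, Margulis and Mozes \cite{EMM05} proved it for Diophantine rectangles. See \cite{LMW} for a rate, \cite{BBRR} for the smallest gaps and \cite{KMW} for three-dimensional boxes. VanderKam \cite{VdK} treated higher correlations of generic tori of high dimension. In two dimensions, Aistleitner, Blomer and Radziwi\l\l{} \cite{ABR} computed the triple correlation on average over all flat tori. Their family has two shape parameters, one for each of the two inequalities that define a close triple. Rectangles have only one, and most triples of modes are not close for any value of it.

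For point scatterers, Rudnick and Uebersch\"ar \cite{RU} showed that a fixed self-adjoint extension in two dimensions does not change the limiting spacing distribution. Kurlberg \cite{Kur} proved level repulsion on the cubic three-torus, and Lutsko \cite{Lut} recently found the limiting law there. In that case the unperturbed eigenvalues are integers, so distinct ones are never close. We know of no earlier unconditional proof of repulsion for irrational rectangles, individually or on average.

In this paper we compute the averaged triple correlation of rectangles, and use it to prove the predicted bound $O(s^2)$. The link between the two problems is an idea that Griffin \cite{Griffin}, following Kurlberg and Uebersch\"ar \cite{KU}, used to localise eigenfunctions. A correlation theorem for the unperturbed levels, combined with Chebyshev's inequality, shows that the Green's function is usually governed by a few neighbouring poles. We apply this to the spectral equation. Two poles on their own cannot produce a small spacing, so small spacings can be charged to close triples.

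The triple correlation reduces to counting small values in a pencil of ternary quadratic forms. Bourgain \cite{Bourgain} treated pencils in which a single diagonal coefficient varies, but his factorisation into Dirichlet polynomials is not available for ours. Lindenstrauss, Mohammadi, Wang and Yang \cite{LMWY} proved a much deeper counting theorem for individual Diophantine forms. We need a statement on average, with polynomial uniformity as the form degenerates, and we prove it directly by rescaling and van der Corput's method.

Our main theorems are averages over $\alpha$. For individual rectangles we obtain only Corollary \ref{cor}. We do not prove a matching lower bound for small spacings, and we do not treat scatterers at irrational points, where extra logarithms are predicted \cite{BGS}.

\section{Setup}

Let $\alpha$ range over a fixed compact interval $I_0\subset(0,\infty)$. The Dirichlet Laplacian on $[0,\pi/\sqrt\alpha]\times[0,\pi]$ has eigenvalues
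\[
\lambda_\xi=\alpha m^2+n^2,
\]
indexed by the \emph{modes} $\xi=(m,n)$ with integers $m,n\ge1$. Allowing $m,n\ge0$ gives the spectrum of the torus with sides twice as long, with the multiplicity due to sign changes removed. Everything below holds for either set of modes. The mean density of eigenvalues is $\rho=\pi/(4\sqrt\alpha)$.

A point scatterer assigns a weight $r_\xi$ to each mode. In the rectangle we place it at $(\pi z_1/\sqrt\alpha,\pi z_2)$ with $z_1,z_2\in(0,1)$ rational, and then
\[
r_\xi=4\sin^2(\pi mz_1)\sin^2(\pi nz_2).
\]
On the torus its position is irrelevant and $r_\xi=\frac14\#\{(\pm m,\pm n)\}$. In both cases the nonzero weights lie in an interval $[r_*,4]$ with $r_*>0$. Counting lattice points in residue classes gives
\begin{equation}\label{weyl}
\sum_{\lambda_\xi\le x}r_\xi=\rho x+O(\sqrt x)\qquad(x\ge1).
\end{equation}
We take $\alpha$ irrational, so that the $\lambda_\xi$ are distinct, and put
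\[
F(E)=\sum_\xi r_\xi\left(\frac1{\lambda_\xi-E}-\frac{\lambda_\xi}{\lambda_\xi^2+1}\right).
\]
The new eigenvalues of a fixed self-adjoint extension are the solutions of
\begin{equation}\label{weak}
F(E)=\beta,
\end{equation}
and those of the strongly coupled scatterer are the solutions of
\begin{equation}\label{strong}
F(E)=\beta-\rho\log E.
\end{equation}
Here $\beta\in\RR$ is fixed; see \cite{Shig,Ueb} for both quantisations. Each equation has exactly one solution between consecutive positive poles of $F$. We list the positive solutions as $E_1<E_2<\cdots$. As usual, modes that do not feel the scatterer are left out.

We write $e(x)=e^{2\pi ix}$. For a lattice $\Lambda\subset\RR^3$ of covolume one, with dual $\Lambda^*$, we set
\[
\fa(\Lambda)=\max_{0\ne v\in\Lambda}|v|^{-1}+\max_{0\ne k\in\Lambda^*}|k|^{-1}.
\]
We will use the form $Q(v)=v_1v_3-v_2^2$ and the linear maps
\[
g_{\ell,r}v=\big(\ell(v_1-2rv_2+r^2v_3),\ v_2-rv_3,\ v_3/\ell\big).
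\]
These preserve $Q$ and volume, and $g_{K,r'}g_{\ell,r}=g_{K\ell,r+r'/\ell}$. The Appendix shows that, for $\ell,R,V\ge1$ and uniformly in $\Lambda$,
\begin{gather}
\int_{-2}^2\fa(g_{\ell,r}\Lambda)\,dr\ll_\epsilon\ell^\epsilon\fa(\Lambda),\label{height}\\
\#\{v\in\Lambda:|v|\le R,\ |Q(v)|\le V\}\ll_\epsilon R^{1+\epsilon}\big(V+\sqrt V\,\fa(\Lambda)\big).\label{cone}
\end{gather}

\section{Statement of Results}

For intervals $J_1,J_2$, let $N_3(\alpha,T;J_1,J_2)$ be the number of ordered triples of distinct modes with
\[
\lambda_{\xi_0}\le T,\qquad\lambda_{\xi_1}-\lambda_{\xi_0}\in J_1,\qquad\lambda_{\xi_2}-\lambda_{\xi_0}\in J_2.
\]
Our first theorem, proved in Section 6, says that this count is Poissonian on average.

\begin{thm}\label{thm1}
There is an absolute constant $\eta>0$ with the following property. Fix $L\ge1$. Uniformly for $T\ge2$ and intervals $I\subset I_0$ and $J_1,J_2\subset[-L,L]$,
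\[
\int_IN_3(\alpha,T;J_1,J_2)\,d\alpha=T\,|J_1|\,|J_2|\int_I\rho^3\,d\alpha+O_{I_0,L}(T^{1-2\eta}).
\]
\end{thm}

In particular all three intervals may shrink like a small power of $T$. Now put
\[
P(\alpha,T,s)=\frac1T\,\#\{j:T\le E_j\le2T,\ E_{j+1}-E_j\le s\}.
\]
The window $[T,2T]$ contains $\asymp T$ new eigenvalues, so $P$ is comparable to the proportion of spacings below $s$. Our second theorem and its corollary are proved in Section 7.

\begin{thm}\label{thm2}
Fix $\beta$ and a scatterer as in Section 2. At strong coupling \eqref{strong}, for large $T$ and all $T^{-\eta}\le s\le1$,
\[
\int_{I_0}P(\alpha,T,s)\,d\alpha\ll s^2.
\]
For a fixed extension \eqref{weak}, the same bound holds for $T^{-\eta}\le s\le c/\log T$ with some $c>0$. The constants depend only on $I_0$, $\beta$ and the scatterer.
\end{thm}

\begin{cor}\label{cor}
For almost every $\alpha>0$, the following hold for all $\beta$ and all scatterers as in Section 2, with constants depending on these and on $\alpha$.
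\begin{enumerate}
\item At strong coupling there is a sequence $T\to\infty$ along which
$P(\alpha,T,s)\ll s^2\log^2(2/s)$ for all $T^{-\eta}\le s\le1$. Hence, if the limiting spacing distribution exists, it gives mass $O(s^2\log^2(2/s))$ to $[0,s]$.
\item In both quantisations, $P(\alpha,T,s)\ll s^2(\log T)^3$ for all large $T$ and all $T^{-\eta}\le s\le1$.
\end{enumerate}
\end{cor}

By the second part, even a single self-adjoint \v{S}eba operator has level repulsion at all high energies, on scales below a negative power of $\log T$.

\section{Truncation}

Put $T=R^2$. For $x=(x_0,x_1,x_2)$ and $y=(y_0,y_1,y_2)$ in $[0,\infty)^3$, write $\lambda_i=\alpha x_i^2+y_i^2$ and
\[
G(x,y)=\big|\{\alpha\in I:\lambda_0\le T,\ \lambda_1-\lambda_0\in J_1,\ \lambda_2-\lambda_0\in J_2\}\big|.
\]
This function is supported where $|x|,|y|\ll R$. The integral in Theorem \ref{thm1} is the sum of $G(\mathbf m,\mathbf n)$ over triples of distinct modes $\xi_i=(m_i,n_i)$. In the coordinates $(\sqrt\alpha\,x_i,y_i)=\sqrt{\lambda_i}(\cos\varphi_i,\sin\varphi_i)$ we have $dx_i\,dy_i=d\lambda_i\,d\varphi_i/(2\sqrt\alpha)$, so
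\begin{equation}\label{main}
\iint G(x,y)\,dx\,dy=T\,|J_1|\,|J_2|\int_I\rho^3\,d\alpha+O(1).
\end{equation}
We must therefore compare a sum with an integral. In this section we remove the region where two coordinates are close. Define
\[
D(x)=x_2^2-x_0^2,\qquad t(x)=\frac{x_1^2-x_0^2}{D(x)},\qquad Q_t(x)=x_1^2-(1-t)x_0^2-tx_2^2,
\]
so that $Q_t(x)=D(x)(t(x)-t)$. For $0<t<1$ put $\sigma=(2\sqrt{t(1-t)})^{-1/3}\ge1$ and
\begin{equation}\label{Mt}
M_tx=\sigma\big(x_1-\sqrt{1-t}\,x_0,\ \sqrt t\,x_2,\ x_1+\sqrt{1-t}\,x_0\big).
\end{equation}
Then $|\det M_t|=1$ and $Q(M_tx)=\sigma^2Q_t(x)$. The columns of $M_t$ are orthogonal, of lengths $\sigma\sqrt{2(1-t)}$, $\sigma\sqrt2$ and $\sigma\sqrt t$, so $\fa(M_t\ZZ^3)\asymp\sigma^2$. Since $\sigma^4\asymp(t(1-t))^{-2/3}$, \eqref{cone} gives, for $V\ge1$,
\begin{equation}\label{pencil}
\#\{\mathbf n\in\ZZ^3:|\mathbf n|\ll R,\ |Q_t(\mathbf n)|\le V\}\ll_\epsilon VR^{1+\epsilon}(t(1-t))^{-3/4}.
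\end{equation}
Call $x$ \emph{$\Delta$-separated} if $|x_i-x_j|\ge\Delta R$ whenever $i\ne j$.

\begin{lem}\label{trunc}
Let $R^{-1}\le\Delta\le1$. The triples of distinct modes for which $\mathbf m$ or $\mathbf n$ is not $\Delta$-separated contribute $O(\Delta^{1/4}R^{2+\epsilon})$ to the sum of $G$. The same bound holds for the corresponding part of the integral \eqref{main}.
\end{lem}

\begin{proof}
We use only that the coordinates are $O(R)$ and that $\lambda_i-\lambda_j\ll1$. Hence we may permute the indices. After replacing $\alpha$ by $1/\alpha$ we may also exchange $\mathbf m$ and $\mathbf n$, so assume that $\mathbf m$ is not separated.

Suppose $m_0=m_1$. Then $0<|n_0^2-n_1^2|\ll1$, so $n_0,n_1\ll1$ and there are $O(R)$ choices of $(\xi_0,\xi_1)$. If also $m_2=m_0$, then $n_2\ll1$. Otherwise $n_2\ll|D(\mathbf m)|^{1/2}$ and $G\ll|D(\mathbf m)|^{-1}$. Since $|D(\mathbf m)|^{1/2}\ge|m_2-m_0|$, the total is $O(R\log R)$.

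Now suppose $m_0<m_1<m_2$. Put
\[
A=D(\mathbf m)\ll R^2,\qquad A'=\min(m_1^2-m_0^2,\ m_2^2-m_1^2)\ll\Delta R^2.
\]
For $t=t(\mathbf m)$ we have $t(1-t)\asymp A'/A$ and $Q_t(\mathbf m)=0$. Thus $G\ne0$ implies
\[
Q_t(\mathbf n)=\lambda_1-(1-t)\lambda_0-t\lambda_2\ll1.
\]
Also $G\ll1/A$. Restrict $A$ and $A'$ to dyadic ranges. By the divisor bound there are $O(A'R^\epsilon)$ choices for the pair of coordinates defining $A'$, and then there are $O(\sqrt A)$ choices for the third. By \eqref{pencil}, these ranges contribute
\[
\ll A'\sqrt A\cdot A^{-1}(A/A')^{3/4}R^{1+2\epsilon}=(AA')^{1/4}R^{1+2\epsilon}\ll\Delta^{1/4}R^{2+2\epsilon}.
\]

In the integral, the condition $|x_i-x_j|<\Delta R$ confines $\varphi_i$ to a set of measure $O((\Delta R)^{1/2}\lambda_i^{-1/4})$ once the other variables are fixed. This gives $O(\Delta^{1/2}R^2)$.
\end{proof}

\section{Equidistribution in a Pencil of Cones}

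A close triple has $t(\mathbf m)$ within about $R^{-2}$ of $t(\mathbf n)$. We show that the values of $t$ on $\ZZ^3$ equidistribute slightly below this scale.

For a lattice $\Lambda$ of covolume one, let $\mu_\Lambda$ be counting measure on $\Lambda$ minus Lebesgue measure, and let $|\mu_\Lambda|$ be their sum. For a real function $f$ on a bounded set $\Omega$, define
\[
\cD_\Lambda(\Omega,f,\delta)=\frac1\delta\int_\RR\big|\mu_\Lambda\{v\in\Omega:u\le f(v)<u+\delta\}\big|\,du.
\]
This is subadditive over disjoint sets and lies between $|\mu_\Lambda(\Omega)|$ and $|\mu_\Lambda|(\Omega)$. It is unchanged when $(f,\delta)$ is replaced by $(af+b,|a|\delta)$. Changing $f$ by at most $\epsilon\delta$ changes it by at most $2\epsilon|\mu_\Lambda|(\Omega)$.

\begin{prop}\label{equi}
There is an absolute constant $c_0>0$ such that the following holds for every sufficiently small $\gamma>0$. Let $B\subset[0,R^{1+\gamma}]^3$ be a cube whose points are all $R^{-\gamma}$-separated, with $x_1$ between $x_0$ and $x_2$. Then
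\[
\cD_{\ZZ^3}(B,t,R^{-2-\gamma})\ll R^{3-c_0}.
\]
\end{prop}

On small pieces of $B$, a change of variables will turn $t$ into the model function
\[
\tau(v)=\frac{Q(v)}{v_3^2}=\frac{v_1}{v_3}-\frac{v_2^2}{v_3^2}.
\]
We begin with two lemmas on $\tau$, in the convex region
\[
\cR_\gamma=\{v\in\RR^3:|v|\le S^{1+\gamma},\ v_3\ge S^{1-\gamma}\}.
\]
We write $X\lessapprox X'$ if $|X|\ll S^{O(\gamma)}X'$ with an absolute constant in the exponent, and $X\approx X'$ if this holds in both directions. A quantity is \emph{negligible} if it is $O_N(S^{-N})$ for every $N$. If $\fa(\Lambda)\le S^\gamma$, then the nonzero vectors of $\Lambda$ and $\Lambda^*$ have length at least $S^{-\gamma}$. The number of lattice points in any set is then $O(S^{3\gamma})$ times the volume of its unit neighbourhood.

\begin{lem}\label{fourier}
Let $\theta=10^{-3}$ and let $\gamma>0$ be sufficiently small. Suppose that $\fa(\Lambda)\le S^\gamma$. Let $a$ be a smooth real function supported in $\cR_\gamma$, with $\partial^ja\ll_jS^{(\gamma-1)|j|}$ for all multi-indices $j$. Then
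\[
\int_{|y|\le S^{2+\gamma}}\Big|\int a(v)\,e(y\tau(v))\,d\mu_\Lambda(v)\Big|^2dy\lessapprox S^{6-\theta}.
\]
\end{lem}

\begin{proof}
If $|y|\le S^{1-\theta}$, each derivative of $a\,e(y\tau)$ gains a factor $\lessapprox S^{-\theta}$, so the inner integral is negligible by Poisson summation. For larger $|y|$, the Lebesgue part is negligible by integration by parts in $v_1$. It therefore suffices to bound
\[
\mathcal E=\int\psi(y/Z)\Big|\sum_{v\in\Lambda}a(v)e(y\tau(v))\Big|^2dy,\qquad S^{1-\theta}\le Z\le S^{2+\gamma},
\]
where $\psi\ge\mathbf 1_{[1,2]}$ is smooth and supported in $[1/2,3]$. Put $Y=S^2/Z$.

\emph{Step 1: differencing.} Let $S^{1/3}\le W\le S^{3/4}$. The sum over $v$ equals $W^{-2}$ times the integral over $z\in\RR^2$ of its restriction to $(v_2,v_3)\in z+[0,W)^2$. Only a set of $z$ of area $\lessapprox S^2$ contributes. Cauchy--Schwarz in $z$ gives
\begin{equation}\label{vdc}
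\mathcal E\lessapprox\frac{S^2}{W^2}\sum_{\substack{w\in\Lambda\\|w_2|,|w_3|\le W}}|\cJ_w|,
\end{equation}
where, with $b_w(x)=a(x+w/2)a(x-w/2)$,
\[
\cJ_w=\sum_{x\in\Lambda+w/2}b_w(x)\int\psi(y/Z)\,e\big(y\tau(x+w/2)-y\tau(x-w/2)\big)\,dy.
\]
A direct calculation gives $\tau(x+w/2)-\tau(x-w/2)=\Phi_w(x)/q$, where $q=x_3^2-w_3^2/4\approx S^2$ and
\begin{equation}\label{Phi}
\begin{gathered}
\Phi_w(x)=w_1x_3-2w_2x_2+w_3\Big(\frac{2x_2^2}{x_3}-x_1+\varepsilon_w\Big),\\
\varepsilon_w=\frac{(w_2x_3-w_3x_2)^2}{2x_3q}\lessapprox\frac{W^2}S.
\end{gathered}
\end{equation}
The $y$-integral is negligible unless $|\Phi_w(x)|\le S^{3\gamma}Y$. As $Y\le S^{1+\theta}$, we may therefore assume $|w|\lessapprox W$. On $\cR_\gamma$ we have
\begin{equation}\label{grad}
\partial_1\Phi_w=-w_3,\qquad\nabla\Phi_w-(0,-2w_2,w_1)\lessapprox|w_3|.
\end{equation}
Hence one of the three partial derivatives has size $\approx|w|$ throughout $\cR_\gamma$. Each further derivative gains a factor $\lessapprox1/S$. Substituting $y=hq$, we may also write
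\begin{equation}\label{Jh}
\cJ_w=\int\sum_{x\in\Lambda+w/2}b_w(x)\,q\,\psi(hq/Z)\,e(h\Phi_w(x))\,dh,\qquad h\approx1/Y.
\end{equation}

\emph{Step 2: the range $Z\le S^{8/5}$.} Take $W=S^{1/3}$ and apply Poisson summation in \eqref{Jh}. Since $h\nabla\Phi_w\lessapprox S^{-1/15}$, the nonzero frequencies are negligible. If $|w|\ge S^{2\theta}$, then $S|w|/Y\ge S^\theta$, and integration by parts shows that the zero frequency is negligible too. The remaining $\lessapprox S^{6\theta}$ vectors have $\cJ_w\lessapprox ZS^3$. Thus $\mathcal E\lessapprox S^{6-1/15+6\theta}$, which is enough.

From now on $Z>S^{8/5}$, so that $S^{-\gamma}\le Y\le S^{2/5}$. Take
\[
W=S^{1/2+\theta},\qquad U=YS^{12\theta}.
\]
By \eqref{vdc}, it remains to prove
\begin{equation}\label{goal}
\sum_w|\cJ_w|\lessapprox S^{4-\theta}W^2.
\end{equation}
The term $w=0$ is $\lessapprox S^5=S^{4-2\theta}W^2$.

\emph{Step 3: the terms $w\ne0$ with $|w_3|\le U$.} Up to a negligible error, $\cJ_w\lessapprox Z\,\#\cV_w$, where
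\[
\cV_w=\{x\in(\Lambda+w/2)\cap\cR_\gamma:|\Phi_w(x)|\le S^{3\gamma}Y\}.
\]
Take a grid of cubes of side $\nu$, with $1\le\nu\le S$, and consider its columns in the direction of the large partial derivative. By the mean value theorem, two points of $\cV_w$ in the same column are at distance $\lessapprox\nu+Y/|w|$. With $\nu=1$ this gives
\[
\#\cV_w\lessapprox S^2(1+Y/|w|).
\]
Summing dyadically, the vectors with $0<|w|\le U$ contribute $\lessapprox S^2U^3$ to $\sum\#\cV_w$.

For $|w|>U$ we take $\nu=S^{13\theta}$, and then $\cV_w$ meets $\lessapprox S^2/\nu^2$ cubes. Call $w$ exceptional if two points of $\cV_w$ differ by some $\zeta\in\Lambda$ with $|\zeta|\le2\nu$ and $|(\zeta_2,\zeta_3)|\ge1$. If $w$ is not exceptional, each cube contains $\lessapprox\nu$ points of $\cV_w$, so $\#\cV_w\lessapprox S^2/\nu$. There are $\lessapprox UW^2$ such $w$.

If $w$ is exceptional, \eqref{grad} gives $w_1\zeta_3-2w_2\zeta_2\lessapprox U\nu$. For each of the $\lessapprox\nu^3$ choices of $\zeta$, this places $w$ in a box whose sides are $\lessapprox W$, $U\nu$ and $U$. So there are $\lessapprox\nu^4U^2W$ exceptional $w$, each with $\#\cV_w\lessapprox S^2$. Since $U/W\le S^{-1/10+11\theta}$, this step contributes
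\[
\lessapprox ZS^2\Big(\frac{UW^2}\nu+\nu^4U^2W\Big)\le S^4W^2\big(S^{-\theta}+S^{-1/10+75\theta}\big),
\]
in accordance with \eqref{goal}.

\emph{Step 4: the terms with $|w_3|>U$.} Put $H=|w_3|/Y$, so that $S^{12\theta}\le H\lessapprox|w_3|$. Poisson summation gives $|\cJ_w|\le\sum_{k\in\Lambda^*}|\cI_k|$, with
\[
\cI_k=\iint b_w(x)\,q\,\psi(hq/Z)\,e(h\Phi_w(x)-k\cdot x)\,dh\,dx.
\]
By integration by parts we may restrict to $|k|\lessapprox W$. The phase is linear in $x_1$ with slope $-(hw_3+k_1)$, so we may also assume $|k_1|\approx H$.

Use the variables $X=x_2/x_3\lessapprox1$ and $z=x_3/S\approx1$. By \eqref{Phi}, $\Phi_w=-w_3(x_1-f)$, where
\[
f=x_3\,g(X)+\varepsilon_w,\qquad g(X)=2X^2+\frac{w_1-2w_2X}{w_3}.
\]
Integrating over $h$ and substituting $x_1=f+u$, we obtain
\[
\cI_k=\iint\Psi(X,z)\,e(-Sz\,p(X))\,dX\,dz,\qquad p(X)=k_1g(X)+k_2X+k_3,
\]
with amplitude
\[
\Psi=S^2z\,e(-k_1\varepsilon_w)\int b_w(f+u,x_2,x_3)\,Z\widehat\psi(Zw_3u/q)\,e(-k_1u)\,du\lessapprox\frac{S^4}{|w_3|}.
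\]
In the variables $X,z$, the derivatives of $f/S$ are $\lessapprox W$ and those of $k_1\varepsilon_w$ are $\lessapprox W^3/S$. Hence each derivative of $\Psi$ costs a factor $\lessapprox\Pi$, where
\[
\Pi=W^3/S=S^{1/2+3\theta}\le(SH)^{1/2}.
\]

The polynomial $p$ is quadratic with $|p''|=4|k_1|\approx H$. Let $X_0$ be its critical point. Integration by parts in $X$ allows us to insert a smooth cutoff to $|X-X_0|\lessapprox(SH)^{-1/2}$, with negligible error. Therefore
\begin{equation}\label{Ik}
\cI_k\lessapprox S^{7/2}H^{-1/2}|w_3|^{-1}.
\end{equation}
On the support of the cutoff, $S(p(X)-p(X_0))\lessapprox1$. Integration by parts in $z$ now shows that $\cI_k$ is negligible unless $X_0\lessapprox1$ and $p(X_0)\lessapprox\Pi/S$.

Write $p=p_1X^2+2p_2X+p_3$, so that
\[
\mathbf p=(p_1,p_2,p_3)=\Big(2k_1,\ \frac{k_2}2-\frac{k_1w_2}{w_3},\ k_3+\frac{k_1w_1}{w_3}\Big).
\]
For the surviving $k$ we have
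\[
|\mathbf p|\lessapprox H,\qquad Q(\mathbf p)=p_1\,p(X_0)\lessapprox W^4/S^2=S^{4\theta}.
\]
The map $k\mapsto\mathbf p$ has determinant one, and both it and its inverse have norm $\lessapprox W/|w_3|$. The image of $\Lambda^*$ thus has $\fa\lessapprox W/|w_3|$. By \eqref{cone}, the number of surviving $k$ is $\lessapprox HS^{4\theta}W/|w_3|$. Together with \eqref{Ik} and $H\lessapprox|w_3|$, this yields
\[
\cJ_w\lessapprox S^{7/2+4\theta}\,W\,|w_3|^{-3/2}.
\]
There are $\lessapprox W^2$ vectors $w$ with $w_3$ in a given unit interval. This step therefore contributes $\lessapprox S^{7/2+4\theta}W^3U^{-1/2}\lessapprox S^{4-\theta}W^2$, which completes the proof of \eqref{goal}.
\end{proof}

\begin{lem}\label{model}
There is an absolute constant $0<\gamma_1<10^{-3}$ with the following property. Let $\fa(\Lambda)\le S^{\gamma_1}$ and $S^{-2-\gamma_1}\le\delta\le1$. If $\Omega\subset\cR_{\gamma_1}$ is defined by at most ten polynomial inequalities of degree at most two, then
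$\cD_\Lambda(\Omega,\tau,\delta)\ll S^{3-\gamma_1}$.
\end{lem}

\begin{proof}
Fix $\gamma\le\theta/100$ so small that the bound in Lemma \ref{fourier} is $O(S^{6-\theta/2})$, and put $\gamma_1=\gamma/100$. We smooth both cutoffs in $\cD_\Lambda$.

First replace $\mathbf 1_\Omega$ by its convolution $a$ with a bump function of mass one and radius $S^{1-\gamma}$. The difference is supported within $S^{1-\gamma}$ of ten quadrics or planes, in a ball of radius $2S^{1+\gamma_1}$. This changes $\cD_\Lambda$ by $O(S^{3-\gamma+5\gamma_1})$. Next replace $\mathbf 1_{[0,1)}$ by a Schwartz function $\phi$, obtained by convolution with an approximate identity whose Fourier transform is supported in $[-S^{\gamma/2},S^{\gamma/2}]$. Since $\|\phi-\mathbf 1_{[0,1)}\|_1\ll S^{-\gamma/2}$, this costs $O(S^{3-\gamma/2+6\gamma_1})$. We are left with
\[
\frac1\delta\int\Big|\int a(v)\,\phi\Big(\frac{\tau(v)-u}\delta\Big)d\mu_\Lambda(v)\Big|\,du.
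\]
As $|\tau|\le2S^{4\gamma}$ on $\cR_\gamma$, the range $|u|>3S^{4\gamma}$ is negligible. The function $\widehat\phi(\delta y)$ is bounded and vanishes for $|y|>S^{2+\gamma}$. By Cauchy--Schwarz, Plancherel and Lemma \ref{fourier}, the rest is $O(S^{2\gamma+3-\theta/4})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{equi}]
Put $\ell=R^{3/4}$ and $S=R^{1/4}$, and take $\gamma$ small in terms of $\gamma_1$. On $B$ we have $x_1\approx R$, $|D(x)|\approx R^2$ and $t(x)(1-t(x))\approx1$.

Cut $B$ into the layers $t_0\le t(x)<t_0+\ell^{-2}$, with $t_0\in\ell^{-2}\ZZ$. On a nonempty layer use the coordinates $v=M_{t_0}x$ from \eqref{Mt}. Then $v_3\approx R$, $|v_1|\le v_3$ and $\tau(v)\lessapprox\ell^{-2}$, so $|v_2/v_3|\le1+o(1)$. Cut the layer into the \emph{tiles} $r\le v_2/v_3<r+\ell^{-1}$, with $r\in\ell^{-1}\ZZ$. There are $O(\ell^3)$ tiles in all, each defined by ten inequalities of degree at most two.

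On a tile put $v'=g_{\ell,r}v$. Then
\[
v_3'\approx S,\qquad0\le v_2'/v_3'<1,\qquad\tau(v')=\ell^2\tau(v)\lessapprox1.
\]
Hence $|v'|\lessapprox S$, and the image of the tile lies in $\cR_{\gamma_1}$ and has volume $\lessapprox S^3$. Moreover
\[
t(x)=t_0+\frac{\tau(v')}{\ell^2\,\omega(x)},\qquad\omega(x)=\frac{\sigma^2D(x)}{v_3^2},\qquad|\omega|\approx1.
\]
The function $\omega$ is a quadratic polynomial in $v_1/v_3$ and $v_2/v_3$ with coefficients $\lessapprox1$, so it varies by $\lessapprox\ell^{-1}$ on the tile. Replacing it by one of its values $\omega_0$ changes $t$ by $\lessapprox\ell^{-3}\lessapprox S^{-1}\delta$, where $\delta=R^{-2-\gamma}$.

Call the tile good if $\Lambda=g_{\ell,r}M_{t_0}\ZZ^3$ satisfies $\fa(\Lambda)\le S^{\gamma_1}$. On a good tile, replacing $\omega$ by $\omega_0$ changes $\cD$ by $\lessapprox S^{2+3\gamma_1}$. Lemma \ref{model}, applied at the scale $\ell^2|\omega_0|\delta\approx S^{-2}$, then gives
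\[
\cD_{\ZZ^3}(\text{tile},t,\delta)\ll S^{3-\gamma_1}.
\]
The good tiles therefore contribute $O(R^3S^{-\gamma_1})$.

Let $B'$ be the union of the other tiles. Moving $r$ by at most $1/\ell$ changes $\fa(g_{\ell,r}M_{t_0}\ZZ^3)$ by a bounded factor, and $\fa(M_{t_0}\ZZ^3)\lessapprox1$. By \eqref{height} and Chebyshev's inequality, each layer has $\lessapprox\ell S^{-\gamma_1}$ tiles that are not good. Thus $\vol B'\lessapprox R^3S^{-\gamma_1}$. Since $\mu_{\ZZ^3}(B)\lessapprox R^2$, the estimate for the good tiles also gives $\mu_{\ZZ^3}(B')\lessapprox R^3S^{-\gamma_1}$. It follows that
\[
\cD_{\ZZ^3}(B',t,\delta)\le\mu_{\ZZ^3}(B')+2\vol B'\lessapprox R^3S^{-\gamma_1}.
\]
The proposition holds with $c_0=\gamma_1/5$.
\end{proof}

\section{Triple Correlation}

\begin{proof}[Proof of Theorem \ref{thm1}]
Fix $\gamma\le c_0/10$ for which Proposition \ref{equi} holds, and put
\[
\Delta=R^{-\gamma/4},\qquad\delta=R^{-2-\gamma},\qquad\epsilon_0=R^{-\gamma/3}.
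\]
Cover $[0,CR]^3$, with $C$ a large constant, by a grid of half-open cubes of side $R^{1-\gamma}$. We include or exclude the coordinate planes according to the set of modes. Keep only the cubes whose points are all $\Delta$-separated. No point of a discarded cube is $2\Delta$-separated, so by Lemma \ref{trunc} this changes both the sum and the integral of $G$ by $O(R^{2-\gamma/20})$. In what remains, the three modes are automatically distinct.

The order of the coordinates is constant on each kept cube. We define $t$, $D$ and $Q_t$ there after exchanging the index of the middle coordinate with $1$. Slice the cube into the \emph{cells} $u+j\delta\le t<u+(j+1)\delta$, $j\in\ZZ$. Write $\#\cC$ for the number of integer points in a cell $\cC$. Averaging over $u\in[0,\delta)$ and using Proposition \ref{equi}, we can choose $u$ for each cube so that
\begin{equation}\label{cells}
\sum_\cC|\#\cC-\vol\cC|\ll R^{3-c_0+3\gamma}.
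\end{equation}

Define $G^\pm$ as $G$, but with $I,J_1,J_2$ lengthened or shortened by $\epsilon_0$ at each end, and with $T$ replaced by $(1\pm\epsilon_0)T$. We claim that for large $R$, any cells $\cC,\cC'$, and all $x,x'\in\cC$ and $y,y'\in\cC'$,
\begin{equation}\label{stable}
(1-\epsilon_0)G^-(x',y')\le G(x,y)\le(1+\epsilon_0)G^+(x',y').
\end{equation}
Suppose $\alpha$ is counted by $G(x,y)$. Separation forces the coordinates of $x$ and $y$ to be in opposite orders. They therefore have the same middle index, which we relabel as $1$. Then
\begin{equation}\label{ident}
\begin{aligned}
\lambda_2-\lambda_0&=\alpha D(x)+D(y),\\
\lambda_1-\lambda_0&=t(x)(\lambda_2-\lambda_0)+D(y)\big(t(y)-t(x)\big).
\end{aligned}
\end{equation}
In particular the last product is $O(1)$. Define $\alpha'$ by
\[
\alpha'D(x')+D(y')=\alpha D(x)+D(y).
\]
On a cell, $|D|\ge\Delta^2R^2$ and $D$ varies by $O(R^{2-\gamma})$. So $\alpha\mapsto\alpha'$ is affine with slope $1+O(R^{-\gamma/2})$, and $\alpha'-\alpha\ll R^{-\gamma/2}$. Since $t$ varies by at most $\delta$ on a cell, \eqref{ident} shows that passing from $(\alpha,x,y)$ to $(\alpha',x',y')$ changes every $\lambda_i-\lambda_j$ by $O(R^{-\gamma/2})$. It changes every $\lambda_i$ by $O(R^{2-\gamma/2})$. This proves the second inequality in \eqref{stable}. The first follows by exchanging the roles of $(x,y)$ and $(x',y')$.

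Let $\Gamma(\cC,\cC')$ denote either the supremum or the infimum of $G$ on $\cC\times\cC'$. By \eqref{ident}, $\Gamma\ll\Delta^{-2}R^{-2}$, and $\Gamma=0$ unless $t(x)-t(y)\ll\Delta^{-2}R^{-2}$ throughout $\cC\times\cC'$. Fix one of the two cells, and let $t$ be one of its $t$-values. The cells that can be paired with it lie in the set where $Q_t\ll\Delta^{-2}$ and the middle coordinate is at least $\Delta R$. Their total volume is thus $O(\Delta^{-3}R)$. Since $t(1-t)\gg\Delta^2$, they contain $O(\Delta^{-4}R)$ integer points by \eqref{pencil}. Now \eqref{cells} gives
\[
\sum_{\cC,\cC'}\Gamma(\cC,\cC')\,\big|\#\cC\,\#\cC'-\vol\cC\vol\cC'\big|\ll\Delta^{-6}R^{2-c_0+3\gamma}\ll R^{2-\gamma}.
\]

By \eqref{stable}, the sum of $G$ therefore lies between $(1-\epsilon_0)\iint G^-$ and $(1+\epsilon_0)\iint G^+$, up to an error $O(R^{2-\gamma/20})$. Here we have used Lemma \ref{trunc} for $G^-$ as well. Applying \eqref{main} to $G^\pm$ proves the theorem with $\eta=\gamma/80$.
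\end{proof}

\section{Level Repulsion}

As in \cite{Griffin,KU}, we separate the nearest poles from the rest and control the rest by Chebyshev's inequality. Our sum has terms $1/(p-E)$ rather than their squares, so we need cancellation. It comes from the discrete Hilbert transform
\[
(\cH a)_j=\sum_{i\ne j}\frac{a_i}{i-j},
\]
which Lutsko \cite{Lut} also applies to the spectral equation. We use the classical bounds
\begin{equation}\label{hilbert}
\|\cH a\|_4\ll\|a\|_4,\qquad\#\{j:|(\cH a)_j|\ge u\}\ll\|a\|_1/u;
\end{equation}
see for example \cite{HMW}. To avoid losing a logarithm we sort the poles by their local density, in the manner of a Calder\'on--Zygmund decomposition.

\begin{lem}\label{det}
Let $\cP\subset\RR$ be a finite set of at least three points, with weights $r_p\in[r_*,4]$, and put $F_\cP(E)=\sum_pr_p/(p-E)$. Let $d(p)$ be the least diameter of a three-element subset of $\cP$ containing $p$. Given $s>0$, call $p\in\cP$ narrow if there are $E<p<E'$ with
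\[
E'-E\le s,\qquad|F_\cP(E)|,\ |F_\cP(E')|\le\frac{r_*}{2s}.
\]
Then the number of narrow points is
\[
\ll_{r_*}\Sigma:=\sum_{p\in\cP}\min\big(1,s/d(p)\big)^{5/2}.
\]
\end{lem}

\begin{proof}
By scaling we may take $s=1$. Let $K=2^{k_0}$ be a large constant depending on $r_*$, and set
\[
\cP_*=\{p:d(p)\le K\},\qquad\cP_k=\{p:2^{k-1}<d(p)\le2^k\}\quad(k>k_0).
\]
Then $\#\cP_*+\sum_k2^{-5k/2}\#\cP_k\ll\Sigma$. An interval of length $K$ contains at most two points of $\cP\setminus\cP_*$. So there are $O(\#\cP_*)$ points within distance $K$ of $\cP_*$, and we need not consider them.

Let $p$ be any other narrow point. Call $p'\in\cP$ \emph{near} if $|p'-p|<d(p')/2$. No point of $\cP_*$ is near. Apart from $p$ there is at most one near point. Indeed, if $p'$ and $p''$ were two, with $|p''-p|\le|p'-p|$, then $\{p,p',p''\}$ would have diameter less than $d(p')$.

If there is a near point to the left of $p$, take $x=E'$, and otherwise take $x=E$. The near terms of $F_\cP(x)$ then have the same sign, and the term of $p$ has modulus at least $r_*$. Consequently
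\begin{equation}\label{far}
\Big|\sum_{p'\text{ not near}}\frac{r_{p'}}{p'-x}\Big|\ge\frac{r_*}2,\qquad|x-p|\le1.
\end{equation}

Let $a^{(k)}_i$ be the total weight of $\cP_k$ in $[2^ki,2^k(i+1))$. This interval contains at most four points of $\cP_k$, so $a^{(k)}_i\le16$. Put $j_k=\lfloor2^{-k}p\rfloor$. For $p'$ in the $i$th interval with $|i-j_k|\ge3$,
\[
\frac1{p'-x}=2^{-k}\Big(\frac1{i-j_k}+O\Big(\frac1{(i-j_k)^2}\Big)\Big).
\]
The five remaining intervals contain $O(1)$ points of $\cP_k$, including any near ones. Those that are not near satisfy $|p'-x|\ge2^{k-2}-1$. Hence $\cP_k$ contributes
\[
2^{-k}\big((\cH a^{(k)})_{j_k}+O(1)\big)
\]
to the sum in \eqref{far}. The errors add up to $O(1/K)$, and we choose $K$ so that this is at most $r_*/8$.

Similarly, let $a^*_i$ be the weight of $\cP_*$ in $[i,i+1)$ and put $j=\lfloor p\rfloor$. As $p$ is further than $K$ from $\cP_*$, this set contributes
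\begin{equation}\label{dense}
(\cH a^*)_j+O\Big(\sum_{i\ne j}\frac{a_i^*}{(i-j)^2}\Big).
\end{equation}
By \eqref{far}, either \eqref{dense} has modulus at least $r_*/8$, or there is a $k>k_0$ with
\[
|(\cH a^{(k)})_{j_k}|\ge\frac{2^kr_*}{8k^2}.
\]

By the second bound in \eqref{hilbert} and Chebyshev's inequality, the first alternative allows $O(\#\cP_*)$ values of $j$. Each accounts for at most two points $p$. By the first bound in \eqref{hilbert}, the second alternative allows $O(k^82^{-4k}\#\cP_k)$ values of $j_k$. Each accounts for $O(2^k)$ points $p$. The total is
\[
\ll\#\cP_*+\sum_kk^82^{-3k}\#\cP_k\ll\Sigma.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\cP$ be the set of poles of $F$ in $[0,3T]$. By \eqref{weyl} and partial summation,
\[
\sum_{\lambda_\xi\le3T}\frac{r_\xi\lambda_\xi}{\lambda_\xi^2+1}=\rho\log T+O(1).
\]
For $T\le E\le2T+1$, the terms of $F(E)$ with $\lambda_\xi>3T$ are $O(T/\lambda_\xi^2)$ and sum to $O(1)$. In this range, therefore,
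\[
F_\cP(E)=F(E)+\rho\log T+O(1).
\]
Thus $F_\cP(E_j)\ll1$ at strong coupling, and $F_\cP(E_j)\ll\log T$ for a fixed extension.

Each spacing encloses exactly one pole. If the spacing is at most $s$, this pole is narrow, provided that $s\le c$ in the first case or $s\le c/\log T$ in the second, with $c$ small. The range $c<s\le1$ in the first case is trivial, because $P\ll1$.

Let $n(\alpha,T,u)$ count the modes $\xi$ with $\lambda_\xi\le3T$ for which two other modes have eigenvalues within $u$ of $\lambda_\xi$. Lemma \ref{det} gives
\begin{equation}\label{major}
P(\alpha,T,s)\ll\cM(\alpha,T,s):=\frac1T\sum_{k\ge0}2^{-5k/2}\,n(\alpha,T,2^ks).
\end{equation}
For $T^{-\eta}\le u\le1$, Theorem \ref{thm1} yields
\[
\int_{I_0}n(\alpha,T,u)\,d\alpha\le\int_{I_0}N_3(\alpha,3T;[-u,u],[-u,u])\,d\alpha\ll u^2T.
\]
The same bound is trivial for $u>1$, since $n\ll T$. Hence
\begin{equation}\label{mean}
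\int_{I_0}\cM(\alpha,T,s)\,d\alpha\ll s^2\sum_{k\ge0}2^{-k/2}\ll s^2\qquad(T^{-\eta}\le s\le1),
\end{equation}
which proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For each of the two sets of modes, $\cM$ is independent of $\beta$ and of the scatterer. Outside the ranges of $s$ in which \eqref{major} was proved, both claims follow from $P\ll1$. It is therefore enough to prove them for $\cM$ and almost every $\alpha\in I_0$.

By \eqref{mean}, the functions
\[
\sum_{0\le i\le\eta j}\frac{4^i}{(i+1)^2}\,\cM(\alpha,2^j,2^{-i})
\]
have integrals bounded uniformly in $j$. By Fatou's lemma, for almost every $\alpha$ they are bounded along a subsequence of $j$. As $\cM$ is nondecreasing in $s$, this gives (1).

Again by \eqref{mean}, the set of $\alpha$ with $\cM(\alpha,2^j,2^{-i})>4^{-i}j^3$ for some $0\le i\le\eta j$ has measure $O(j^{-2})$. Since $T\cM$ is nondecreasing in $T$ and $s$, the Borel--Cantelli lemma gives (2).
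\end{proof}

\appendix
\section{}

For a fixed lattice, \eqref{height} follows from the work of Eskin, Margulis and Mozes \cite{EMM98}, and \eqref{cone} is close to Huxley's bound for rational points near a curve \cite{Hux}. We need the dependence on the lattice, so we give the proof. The method is that of \cite{EMM98}.

\begin{prop}
The bounds \eqref{height} and \eqref{cone} hold for every lattice $\Lambda\subset\RR^3$ of covolume one.
\end{prop}

\begin{proof}
For $K\ge2$ and $v\ne0$ we have
\begin{equation}\label{onevec}
\int_{-2}^2\frac{dr}{|g_{K,r}v|}\ll\frac{\log K}{|v|}.
\end{equation}
To see this, let $|v|=1$. If $|v_3|$ is below a small absolute constant, the first two coordinates of $g_{K,r}v$ have norm $\gg1$. Otherwise $|g_{K,r}v|\gg|r-v_2/v_3|+1/K$. The bound \eqref{onevec} also holds for the inverse transpose of $g_{K,r}$, which is conjugate to $g_{K,r}$ by the matrix of $Q$.

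Let $v$ be a shortest nonzero vector of $\Lambda$. For $g=g_{K,r}$ with $|r|\le2$, let $gv'$ be one of $g\Lambda$. Suppose $v'\ne\pm v$. Since $\|g^{\pm1}\|\ll K$, we have $|v'|\ll K^2|v|$. As $v\times v'$ is a nonzero vector of $\Lambda^*$, it follows that $\fa(\Lambda)^{-1}\ll K^2|v|^2$. Hence
\[
|gv'|^{-1}\ll K|v|^{-1}\ll K^2\fa(\Lambda)^{1/2}\ll\fa(\Lambda)+K^4.
\]
When $v'=\pm v$ we use \eqref{onevec}. Arguing in the same way for $\Lambda^*$, we obtain
\[
\int_{-2}^2\fa(g_{K,r}\Lambda)\,dr\ll\fa(\Lambda)\log K+K^4,
\]
with an absolute implied constant.

Let $m(\ell)$ be the integral in \eqref{height}. For $\ell\ge1$, the image of Lebesgue measure on $[-2,2]^2$ under $(r,r')\mapsto r+r'/\ell$ has density at least $2$ on $[-2,2]$. Therefore
\[
m(K\ell)\le\int_{-2}^2\int_{-2}^2\fa(g_{K,r'}g_{\ell,r}\Lambda)\,dr'\,dr\ll m(\ell)\log K+K^4.
\]
Choose $K$ so large that this gives $m(K\ell)\le K^\epsilon m(\ell)+O(K^4)$. We have $m(\ell)\ll K\fa(\Lambda)$ for $1\le\ell\le K$, and $\fa(\Lambda)\gg1$. Iteration proves \eqref{height}.

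By Minkowski's second theorem, a ball of radius $\nu\ge1$ about the origin contains $O(\nu^3+\nu^2\fa(\Lambda))$ points of $\Lambda$. In \eqref{cone} we may assume $|v_1|\le|v_3|$ by symmetry. The vectors with $|v_3|\le2\sqrt V$ lie in a ball of radius $O(\min(R,\sqrt V))$, and their number satisfies the required bound.

Divide the other vectors into dyadic ranges $R'/2<|v_3|\le R'$ with $2\sqrt V\le R'\le2R$, and put $\ell=R'/\sqrt V$. Here $|v_2/v_3|\le\sqrt2$. The first coordinate of $g_{\ell,r}v$ is
\[
\ell\,\frac{Q(v)+(v_2-rv_3)^2}{v_3},
\]
so $|g_{\ell,r}v|\ll\sqrt V$ whenever $|r-v_2/v_3|\le1/(2\ell)$. The number of vectors in the range is therefore
\[
\ll\ell\int_{-2}^2\big(V^{3/2}+V\fa(g_{\ell,r}\Lambda)\big)\,dr\ll R'^{\,1+\epsilon}\big(V+\sqrt V\,\fa(\Lambda)\big).
\]
Summing over $R'$ proves \eqref{cone}.
\end{proof}

\end{document}
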